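\documentclass[11pt,a4paper]{article}
\usepackage{jheppub}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\Lag}{{\cal L}}
\newcommand{\lb}{\bar\ell}

\title{Black holes and naked singularities in the gravitational collapse of k-essence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\abstract{We treat the spherically symmetric collapse of self-gravitating k-essence analytically. For every smooth Lagrangian that reduces to the free one at small gradients, we prove that data which form a trapped surface for the free field form a k-essence black hole once they are scaled to a large enough size. The exterior stays smooth for all time, superluminal signals escape across the event horizon, and the light and sound horizons merge. Their separation is proportional to the logarithmic growth rate of the mass. For the superluminal Born-Infeld Lagrangian we prove that collapse has a second outcome. Thin ingoing shells lighter than an explicit critical mass form a curvature singularity that k-essence signals make visible from infinity, so that no choice of time coordinate gives a global evolution. The critical mass is sharp. Just above it there are black holes in which almost the whole region inside the shell can signal to infinity.}

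\begin{document}
\maketitle
\flushbottom

\section{Introduction}

k-essence is a scalar field with a non-canonical kinetic term, introduced to explain why cosmic acceleration begins when it does \cite{ams}. Models that accomplish this pass through a superluminal phase \cite{bcd}, which need not conflict with causality \cite{bmv2}. Such a field does not respect the usual boundary of a black hole. A test field accreting onto a Schwarzschild black hole can have a sound horizon inside the light horizon, and signals then get out \cite{bmv,agsv}.

Akhoury, Garfinkle and Saotome \cite{ags} simulated the self-gravitating problem for four Lagrangians. They found black holes with two horizons, which later merge, and saw no sign of naked singularities. Some of their simulations of the superluminal Born-Infeld model stopped because the time slices ceased to be spacelike for the k-essence field, and they asked whether another time coordinate would avoid this. Leonard, Ziprick, Kunstatter and Mann \cite{lzkm} found the same behavior in a second slicing but left the question open. They also asked whether the region from which signals escape, which was very small in their simulations, can be large. Later simulations examined critical collapse and loss of hyperbolicity in other models \cite{bll,gb,bcpb}. A divergence of the coordinate speed of sound is now often regarded as a gauge effect \cite{rubio}.

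Rigorous results on black hole formation and on the exterior region are available for the free scalar field \cite{chr91,daf,dr}. For the subluminal Born-Infeld field without back reaction, both large smooth solutions \cite{ww} and singularities \cite{eh,cl,bgrv} have been studied. To our knowledge, the outcome of asymptotically flat collapse with a nonlinear kinetic term of the kind considered in \cite{ags} has been accessible only numerically.

In this paper we prove that the picture found in \cite{ags} holds, for infinite time and for every smooth Lagrangian with a free field limit, when the black hole is large. We also derive a law for the separation of the two horizons (theorem \ref{general}). We then treat the superluminal Born-Infeld model in a regime where the nonlinearity is of order one. There we find a sharp critical mass below which thin shells form naked singularities, and we compute the size of the escape region when a black hole forms instead (theorem \ref{shell}). This answers both of the questions above.

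Section 2 sets up the equations, section 3 contains the results, and section 4 discusses them. The derivation of the equations and the main estimates are given in two appendices.

\section{Methods}

We use units with $\kappa=8\pi G=1$ and measure masses as lengths. With $X=-\frac12\nabla^a\phi\nabla_a\phi$, the field equations are
\begin{equation}
G_{ab}=\Lag_X\nabla_a\phi\nabla_b\phi+\Lag g_{ab},\qquad \tilde g^{ab}\nabla_a\nabla_b\phi=0,
\label{field}
\end{equation}
where $\tilde g^{ab}=\Lag_Xg^{ab}-\Lag_{XX}\nabla^a\phi\nabla^b\phi$. We refer to k-essence signals as sound. Their speed is given by $c_s^2=\Lag_X/(\Lag_X+2X\Lag_{XX})$. We take
\begin{equation}
\Lag(X)=\alpha^2\hat\Lag(X/\alpha^2),\qquad \hat\Lag(0)=0,\qquad \hat\Lag'(0)=1,
\label{class}
\end{equation}
with $\hat\Lag$ smooth near zero, and write $\epsilon=\alpha^{-2}$. The free field is the case $\epsilon=0$.

Let $R$ be the area radius, and define the mass $m$ by $F\equiv\nabla^aR\nabla_aR=1-2m/R$. Let $k$ and $n$ be the outgoing and ingoing future null vectors, normalized by $k\cdot n=-1$ and $n(R)=-1$. Define
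\begin{equation}
z=\frac{c_s-1}{c_s+1},\qquad f=\exp\left(-\int_0^X\frac{z\,dX}{(1+z)X}\right),\qquad \gamma=\frac{z}{Xf^2},
\end{equation}
and set $a=f\,k(\phi)$, $b=f\,n(\phi)$. These are the usual Riemann invariants (see e.g. \cite{bab}), in a form that is regular at $X=0$. Since $ab=f^2X$, every smooth function of $X$ is a smooth function of $ab$ near zero. Also $z=\gamma ab$ and $2\gamma(0)=-\Lag_{XX}(0)$. The outgoing and ingoing sound rays have tangents
\begin{equation}
\ell=k-\gamma a^2n,\qquad \lb=n-\gamma b^2k .
\label{rays}
\end{equation}

Instead of choosing a slicing, we use the sound rays as coordinate lines, as is done in gas dynamics (see e.g. \cite{chl}). We write $\partial_v=\lambda\ell$ and $\partial_u=\nu\lb$ with $\lambda,\nu>0$. Appendix \ref{appA} shows that eqs. (\ref{field}) become
\begin{align}
\ell R&=\tfrac12F+\gamma a^2, & \lb R&=-1-\tfrac12\gamma Fb^2,\label{eqR}\\
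\ell m&=\tfrac12R^2(Ea^2-\tfrac12FU), & \lb m&=\tfrac12R^2(U-\tfrac12FEb^2),\label{eqm}\\
\ell b&=(1+z)W-\omega b, & \lb a&=(1+z)W+\bar\omega a,\label{eqab}\\
\ell\ln\nu&=\omega+\eta, & \lb\ln\lambda&=-\bar\omega+\bar\eta,\label{eqln}
\end{align}
where
\begin{gather}
W=\frac{a-\frac12Fb}{R},\qquad \omega=\frac m{R^2}+\frac{RU}2,\qquad \bar\omega=\left(\frac{RE}2-\frac{\gamma m}{R^2}\right)b^2,\label{omega}\\
E=\frac{(1+z)\Lag_X-z\Lag/X}{f^2},\qquad U=\Lag-(1+z)X\Lag_X .
\end{gather}
The quantities $\eta$ and $\bar\eta$ are given in eq. (\ref{eta}). Note that $E=1+O(\epsilon ab)$ and $U=O(\epsilon a^2b^2)$.

When $\ell a$ and $\lb b$ are added as unknowns, this is a semilinear system in which each unknown obeys an ordinary differential equation in $u$ or in $v$. We use the standard consequences of Picard iteration for such systems. Smooth solutions exist locally and are unique. On compact regions they depend smoothly on data and parameters. They can be continued as long as the unknowns stay in a compact set on which the right hand sides are smooth.

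Initial data are given on a slice with metric $dR^2/F+R^2d\Omega^2$, with $F>0$, whose extrinsic curvature has no angular components. This includes time symmetric data. The free data are $\phi$ and its normal derivative $\Pi$, taken to be smooth on $\mathbb R^3$ with $\nabla\phi$ of compact support. The Hamiltonian constraint is $dm/dR=\frac12R^2(\Lag_X\Pi^2-\Lag)$ with $m(0)=0$. The momentum constraint determines the extrinsic curvature algebraically.

\section{Results}

\subsection{The exterior region}

Both theorems rest on two propositions about the region away from the center. Let $\Sigma$ be the part of the initial slice outside some sphere. Let $I$ be a compact segment of the ingoing sound ray that starts on that sphere, and suppose that the solution is smooth near $I$. Label the rays so that $u+v=0$ and $\lambda=1$ on $\Sigma$. If $(u_*,v_*)$ is the inner end of $I$, the region determined by $I\cup\Sigma$ is
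\begin{equation}
{\cal Q}=\{u+v\ge0,\ v\ge v_*,\ u\le u_*\}.
\end{equation}
Put $\theta=Ra$ and $\zeta=Rb$.

\begin{proposition}\label{exist}
Fix $K\ge1$, and let $0<h\le K$ and $1/K\le m_0\le K$. Suppose that
\begin{align*}
&R\ge1/K,\quad m_0\le m\le m_0+h^2,\quad |\zeta|,|\lb\zeta|\le h&&\text{on }I\cup\Sigma,\\
&|\theta|,|\ell\theta|\le h&&\text{on }\Sigma.
\end{align*}
If $\epsilon h^2$ is small enough, the solution exists and is smooth throughout ${\cal Q}$, up to the spacelike curve $R=1/(2K)$ if that is reached. It satisfies
\begin{equation}
|\theta|,|\zeta|,|\ell\theta|,|\lb\zeta|\le Ch,\qquad m_0\le m\le m_0+Ch^2,\qquad |\ln\lambda|\le C .
\label{bounds}
\end{equation}
The constant $C$ and the smallness condition depend only on $K$ and $\hat\Lag$.
\end{proposition}

The proof is in appendix \ref{appB}. The proposition covers large data when $\alpha$ is large, and data near Schwarzschild for any $\alpha$.

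As in \cite{ags}, the light horizon is the set $F=0$ and the sound horizon is the set $\tilde F=0$, where $\tilde F=2\,\ell R=F+2\gamma a^2$. The light and sound \emph{event} horizons bound the regions from which the corresponding signals reach infinity. Radial rays suffice to find these, because for either metric a causal curve remains causal when its angular motion is dropped.

\begin{proposition}\label{hor}
Suppose in addition that $F\ge1/K$ on $\Sigma$ and $F\le-1/K$ at $(u_*,v_*)$. Then for $\epsilon h^2$ small enough the following hold in ${\cal Q}$.
\begin{enumerate}
\item[(i)] Each ingoing sound ray meets the light horizon at a single radius $R_L$, and the sound horizon at a single radius $R_S$. The radius $R_L$ is nondecreasing, and
\begin{equation}
R_L-R_S=\left[-\Lag_{XX}(0)+O(\epsilon^2h^2)\right]\frac{d\ln R_L}{d\tau},
\label{law}
\end{equation}
where $d\tau=\lambda\,dv$ defines advanced time along the light horizon.
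\item[(ii)] There are a light event horizon and a sound event horizon, each extending from $I\cup\Sigma$ to $v=\infty$.
\item[(iii)] As $\tau\to\infty$, the radii of all four horizons tend to the same finite limit $R_f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\mu=\epsilon h^2$ and use $(v,R)$ as coordinates, so that $\partial_R=-(1+O(\mu))\lb$. Eq. (\ref{rays}) gives
\begin{equation}
(1-z^2)k=\ell+\gamma a^2\lb .
\label{k}
\end{equation}
Hence outgoing sound rays and light rays obey, respectively,
\begin{equation}
\frac{dR}{dv}=\tfrac12\lambda\tilde F,\qquad \frac{dR}{dv}=\tfrac12\lambda(1-z^2)F .
\label{ode}
\end{equation}
By eqs. (\ref{eqm}) and (\ref{bounds}), both $\ell m$ and $km$ equal $\frac12\theta^2(1+O(\mu))\ge0$. So once $F\le-1/K$ on an outgoing ray of either kind, $F$ keeps decreasing and $R$ falls at a definite rate. In particular, the edge $u=u_*$ has $F\le-1/K$ and reaches $R=1/(2K)$ at finite $v$. Every ingoing ray therefore runs from $F\ge1/K$ to $F\le-1/K$.

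Eq. (\ref{eqm}) also gives
\begin{equation}
\partial_Rm=\tfrac14F\zeta^2+O(\mu h^2),\qquad \partial_RF=\frac{1-F}R-\frac{F\zeta^2}{2R}+O(\mu),
\end{equation}
while $\tilde F-F$ and its $R$ derivative are $O(\mu)$. So there is a constant $c>0$ such that $\partial_RF\ge c$ and $\partial_R\tilde F\ge c$ wherever $|F|\le2c$. Each of $F$ and $\tilde F$ thus has exactly one zero, and
\begin{equation}
|F|\ge c\min(1,|R-R_L|),\qquad |\tilde F|\ge c\min(1,|R-R_S|).
\label{lower}
\end{equation}
Between the zeros $F=O(\mu)$ and $\partial_R\tilde F=(1+O(\mu))/R_L$. Evaluating $\tilde F$ at $R_L$ gives
\begin{equation}
R_L-R_S=\frac{2\gamma\theta^2}{R_L}(1+O(\mu)).
\label{gap}
\end{equation}
At $F=0$ we have $\lambda^{-1}\partial_vm=\ell m-\gamma a^2\partial_Rm=\frac12\theta^2(1+O(\mu))$. Differentiating $R_L=2m$ then gives
\begin{equation}
\frac{dR_L}{d\tau}=\theta^2(1+O(\mu)).
\label{growth}
\end{equation}
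Since $2\gamma=-\Lag_{XX}(0)+O(\epsilon\mu)$, this proves (i).

The mass is bounded, so $R_L$ has a limit $R_f$, and $\int\theta^2d\tau$ converges by eq. (\ref{growth}). The range of $\tau$ is infinite because $\lambda$ is bounded below. Along the light horizon $d\theta/d\tau$ is bounded, because $\ell\theta$, $\lb\theta$ and $dR_L/d\tau$ are. It follows that $\theta\to0$ there, and eq. (\ref{gap}) gives $R_S\to R_f$.

Now consider either equation in (\ref{ode}). By eq. (\ref{lower}), for any $\Delta>0$ a ray with $R\ge R_f+\Delta$ at a sufficiently late time escapes to infinity, while one with $R\le R_f-\Delta$ falls to $R=1/(2K)$. The escaping and the falling rays form disjoint nonempty open sets. Some ray therefore does neither, and any such ray tends to $R_f$. There is only one, because the right hand side of eq. (\ref{ode}) increases with $R$ near $R_f$ at late times, so that two rays there cannot approach each other. This ray is the event horizon. It never has $F\le-1/K$, so when traced backward it leaves ${\cal Q}$ through $I\cup\Sigma$.
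\end{proof}

\subsection{General Lagrangians}

\begin{theorem}\label{general}
Let $\Lag$ be any Lagrangian of the form (\ref{class}). Let $\phi,\Pi$ be any initial data for which the free scalar field forms a trapped sphere. Then for all sufficiently large $\alpha$, k-essence with the same data forms a black hole. The solution is smooth for all time on and outside both event horizons, and the conclusions of proposition \ref{hor} hold. In particular the horizons merge, and
\begin{equation}
\int_{\tau_1}^\infty(R_L-R_S)\,d\tau=\left[-\Lag_{XX}(0)+O(\alpha^{-4})\right]\ln\frac{R_f}{R_L(\tau_1)} .
\label{sum}
\end{equation}
If $\Lag_{XX}(0)<0$, sound reaches infinity from an open set of events inside the light event horizon. If $\Lag_{XX}(0)>0$, no sound escapes from inside the light event horizon, and an open set of events outside it cannot send sound to infinity.
\end{theorem}

Multiplying all lengths by a constant, with $\phi$ unchanged, divides $\alpha$ by that constant. So the theorem applies equally to any fixed Lagrangian, once the data are scaled to a large enough size. Its hypothesis is an open condition on the data. A general criterion for it is given in \cite{chr91}, and explicit examples appear in section \ref{secBI}.

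\begin{proof}
Let ${\cal S}$ be the trapped sphere of the free solution. Its causal past, down to the initial slice, is compact. By the Raychaudhuri equation $R$ strictly decreases along ingoing light rays there, so our normalization of $n$ is possible.

Follow the ingoing ray through ${\cal S}$ backward in time. Where $F\le0$ we have $2m\ge R\ge R({\cal S})$. Where $F\ge0$, eq. (\ref{eqm}) with $U=0$ shows that $m$ does not decrease. The mass also does not decrease outward along the initial slice. So $2m\ge R({\cal S})$ on this ray and on the part of the slice outside it.

In harmonic coordinates eqs. (\ref{field}) are a quasilinear hyperbolic system, depending smoothly on $\epsilon$ near $\epsilon=0$. Smooth solutions of such systems persist and vary continuously on compact regions under small changes of the data and coefficients \cite{hkm}. Hence for large $\alpha$ the k-essence solution exists on a neighborhood of the past of ${\cal S}$, and converges there with all derivatives to the free solution. Take $I$ to be its ingoing sound ray ending at ${\cal S}$. The hypotheses of propositions \ref{exist} and \ref{hor} then hold with $h=K$ independent of $\alpha$, and $\epsilon h^2\to0$.

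Traced backward out of ${\cal Q}$, the event horizons stay in the neighborhood just described until they reach the center or the initial slice. Everything outside either of them lies in that neighborhood or in ${\cal Q}$, and so is smooth. Integrating eq. (\ref{law}) gives eq. (\ref{sum}).

It remains to compare the event horizons. Near its past end the sound event horizon contains a point $P$ with $F>0$. If $a$ vanished on this horizon everywhere after $P$, then $m$ would be constant along it and $\ell R=F/2$, so the ray would escape. Hence $a\ne0$ somewhere after $P$. By eq. (\ref{k}), outgoing light rays satisfy
\begin{equation}
\frac{du}{dv}=\frac{\lambda\gamma a^2}{\nu},
\label{order}
\end{equation}
and for large $\alpha$ the sign of $\gamma$ is that of $-\Lag_{XX}(0)$.

If $\gamma>0$, the light ray from $P$ passes strictly behind the sound event horizon. It then remains behind a falling sound ray, so $P$ is strictly inside the light event horizon. So are the nearby events just outside the sound event horizon, and these send sound to infinity. If $\gamma<0$, the sound cones lie inside the light cones. The light ray from $P$ now overtakes an escaping sound ray, so $P$ is strictly outside the light event horizon, as are the nearby events just inside the sound event horizon.
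\end{proof}

\subsection{The superluminal Born-Infeld Lagrangian}\label{secBI}

We now fix $\alpha$ and consider the model used in \cite{bmv,ags,lzkm},
\begin{equation}
\Lag=\alpha^2\left[\sqrt{1+2X/\alpha^2}-1\right].
\label{BI}
\end{equation}
Here $\Lag=\alpha^2(c_s-1)$, $\Lag_X=1/c_s$ and $X=2\alpha^2z/(1-z)^2$. Substitution gives
\begin{equation}
f=1-z,\quad \gamma=\frac1{2\alpha^2},\quad E=1,\quad U=0,\quad \eta=-2\gamma aW,\quad \bar\eta=-2\gamma bW .
\end{equation}
Eqs. (\ref{eqR})--(\ref{eqln}) then close without $\ell a$ and $\lb b$, and are polynomial in $a$ and $b$. They remain regular at $z=\pm1$, but they describe a solution of the field equations only while $|z|<1$. Indeed the scalar curvature is
\begin{equation}
{}^{(4)}R=2X\Lag_X-4\Lag=\alpha^2\left(4-3c_s-\frac1{c_s}\right),\qquad c_s=\frac{1+z}{1-z},
\label{curv}
\end{equation}
which diverges as $z\to\pm1$. To find a singularity it is therefore enough to show that a smooth solution of the polynomial system reaches $|z|=1$.

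We use thin ingoing shells, with the short pulse scaling of Christodoulou \cite{chr09}. Call $\psi$ a \emph{profile} if it is smooth, vanishes outside $(0,1)$, and is positive on some interval $(0,v_1]$. In a fixed unit of length, take
\begin{equation}
b=0,\qquad Ra=\delta^{-1/2}\,\psi\left(\frac{R-R_1}\delta\right),\qquad R_1\ge\frac1\delta .
\label{data}
\end{equation}
Equivalently, $d\phi/dR=a/F$ and $\Pi=a/\sqrt F$, with $dm/dR=R^2a^2/(2F)$. Space is flat inside the shell. As $\delta\to0$ the total mass tends to
\begin{equation}
M=\tfrac12\int_0^1\psi^2\,dv .
\end{equation}
By increasing $R_1$ one can make $2m/R$, $\nabla\phi$ and any finite number of derivatives of $\nabla\phi$ as small as desired on the initial slice.

\begin{theorem}\label{shell}
Let
\begin{equation}
M_c=\sqrt{3/8}\,/\alpha .
\end{equation}
Each profile determines masses $M_1$ and $M_2$ with $M_c<M_1\le M_2<\infty$, which do not change when $\psi$ is multiplied by a positive constant. They have the following properties, where in (i) and (ii) $\delta$ is sufficiently small and $R_1\ge1/\delta$ is arbitrary.
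\begin{enumerate}
\item[(i)] If $M<M_1$, a naked singularity forms. There are outgoing sound rays that pass through arbitrarily large scalar curvature, meet no trapped sphere, and reach infinity at bounded retarded time. No foliation by Cauchy surfaces for both metrics covers more than a finite proper time of a distant observer at fixed $R$.
\item[(ii)] If $M>M_2$, a black hole forms. It is smooth for all time on and outside both event horizons, and the conclusions of proposition \ref{hor} hold behind the shell. After the center enters the light event horizon, it can still send sound to infinity for a proper time that tends, as $\delta\to0$, to
\begin{equation}
\Delta t=4M\left[1-\left(1-M_c^2/M^2\right)^{1/3}\right].
\label{window}
\end{equation}
\item[(iii)] There are profiles with $M_2$ arbitrarily close to $M_c$, and profiles with $M_1$ arbitrarily large.
\end{enumerate}
\end{theorem}

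Thus every profile with $M\le M_c$ gives a naked singularity, and $M_c$ cannot be replaced by any larger mass. Suitable profiles give a naked singularity at any mass.

\begin{proof}
We first obtain the limit $\delta\to0$ of the equations in the shell, then analyze its solution, and finally return to $\delta>0$.

\paragraph{The equations in the shell.}
Label the rays by $v=-u=(R-R_1)/\delta$ on the initial slice, so that the shell is $0\le v\le1$. Put
\begin{equation}
x=1/R,\quad a=\delta^{-1/2}x\Theta,\quad b=\delta^{1/2}x^2Z,\quad \lambda=\delta\Lambda,\quad \nu=N/x^2 .
\end{equation}
Then $z=\gamma\Theta Zx^3$ and $F=1-2mx$, and the evolution equations read
\begin{equation}
\begin{aligned}
\partial_vx&=-\Lambda x^2\left(\gamma\Theta^2x^2+\tfrac12\delta F\right),\qquad\qquad \partial_vm=\tfrac12\Lambda\Theta^2,\\
\partial_vZ&=\Lambda\left[(1+3z)\Theta+\delta xZ\left(\tfrac12(1-z)F-mx\right)\right],\\
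\partial_vN&=\Lambda N\left[-4\gamma\Theta^2x^3+\delta x\left(mx-(1-z)F\right)\right],\\
\partial_u\Theta&=N\left[\gamma\Theta^2Zx^2+\delta Z\left(\Theta Zx(\tfrac12-\gamma mx^3)-(\tfrac12+z)F\right)\right],\\
\partial_u\Lambda&=N\Lambda\left[-2\gamma\Theta Zx^2+\delta Z^2x\left(\gamma Fx^2+\gamma mx^3-\tfrac12\right)\right].
\end{aligned}
\label{poly}
\end{equation}
This system is polynomial in the unknowns and in $\delta$, so it is regular at $\delta=0$ and at $x=0$.

Consider first the triangle $-v\le u\le0$. The tangent to the initial slice is $\partial_v-\partial_u=\delta(k/F-n/2)$, so the data are
\begin{equation}
x=\frac1{R_1+\delta v},\quad \Theta=\psi,\quad Z=0,\quad \Lambda=\frac1F,\quad \nu=\frac\delta2-\frac{\gamma\psi^2x^2}F .
\end{equation}
As $\delta\to0$ they converge smoothly, uniformly in $R_1$, to data with $x=N=0$. So in the triangle the solution converges smoothly to the one with $x=N=0$, $\Theta=\psi(v)$ and $\Lambda=1$. The $v$ derivatives of $\ln x$ and $\ln\nu$ tend to zero, so
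\begin{equation}
x\le2\delta,\qquad \nu\ge\delta/4\qquad\text{in the triangle.}
\label{tri}
\end{equation}

All later outgoing rays enter the shell through its front $v=0$, from flat space. We relabel them by taking $u$ to be the value of $x$ there. The data on $v=0$ are then $x=u$, $m=Z=0$ and $N=1$. On the first ray $u=1/R_1$ we have $\Theta\to\psi$ and $\Lambda\to1$. Define the \emph{limit solution} to be the solution of eqs. (\ref{poly}) with $\delta=0$, these data on $v=0$, and $\Theta=\psi$, $\Lambda=1$ on $u=0$. If it exists for $0\le u\le u_1$, $0\le v\le1$, then for small $\delta$ the solution of eqs. (\ref{poly}) exists up to $u_1$ and converges smoothly to it.

On the back of the shell, $v=1$, we have $\zeta=\delta^{1/2}xZ$. Since $Z$ and $\partial_uZ$ are bounded, and $x/\nu$ is bounded (by eq. (\ref{tri}) in the triangle), it follows that up to $u_1$
\begin{equation}
|\zeta|\le C\delta^{1/2}/R,\qquad |\lb\zeta|\le C\delta^{1/2}.
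\label{back}
\end{equation}
By $\lb m=-F\zeta^2/4$, the mass varies by $O(\delta)$ along this ray. The initial slice outside the shell is vacuum. So, provided $|z|<1$ in the shell for $u\le u_*\le u_1$, proposition \ref{exist} applies behind the shell with $h=O(\delta^{1/2})$, and with $K$ independent of $\delta$, $R_1$ and $u_*$.

\paragraph{The limit solution.}
For $\delta=0$ the last two equations of (\ref{poly}) give $\Lambda\Theta^2=\psi^2$. Therefore
\begin{equation}
m=\tfrac12\int_0^v\psi^2dv,\qquad R^3=u^{-3}+6\gamma m,\qquad N=\partial_ux=(x/u)^4,
\label{limit}
\end{equation}
and
\begin{equation}
\partial_u\Theta=z\,\Theta\,\partial_u\ln x,\qquad \partial_u\ln\Lambda=-2z\,\partial_u\ln x .
\label{limit2}
\end{equation}
On $u=0$ we have $x=0$ and $Z=\int_0^v\psi\,dv$, so the solution exists for small $u$ and has small $z$. As long as $|z|\le1$, eq. (\ref{limit2}) bounds $\Theta$ and $\ln\Lambda$ on finite intervals of $u$, and the equation for $\partial_vZ$ then bounds $Z$. So the solution continues. Define
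\begin{equation}
u_-=\inf\{u:\max_v|z|\ge1\},\qquad u_+=\inf\{u:\max_v|z|>1\},
\end{equation}
so that $0<u_-\le u_+$.

We claim that $u_+$ is finite. Suppose instead that $|z|\le1$ for all $u$. With $B=x^2Z$ we have
\begin{equation}
z=\frac{\gamma\Theta B}R,\qquad \partial_vB=\frac{(1+z)\Lambda\Theta}{R^2},\qquad \partial_vR=\frac{\gamma\Lambda\Theta^2}{R^2}.
\label{B}
\end{equation}
For $0<v\le v_1$ we have $\Theta>0$, and hence $B>0$ and $0<z\le1$. By eq. (\ref{limit2}), $\Theta$ increases with $u$ while $\Theta/x$ does not. Since $x\le u$,
\begin{equation}
\psi(v)\le\Theta(u,v)\le Cu\,\psi(v)\qquad\text{for }u\ge1 .
\label{Th}
\end{equation}
Along an outgoing ray, eq. (\ref{B}) gives
\begin{equation}
\frac{dB}{dR}=\frac{1+z}{\gamma\Theta},\qquad \frac{d\ln B}{d\ln R}=\frac{1+z}z\ge2 .
\label{mono}
\end{equation}
For large $u$, let $v(u)$ be the point at which $R$ has grown from $1/u$ to $2/u$. Let $\psi_u$ be the maximum of $\psi$ on $[0,v(u)]$. By eq. (\ref{limit}), $v(u)\to0$ as $u\to\infty$, and so $\psi_u\to0$.

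The first relation in (\ref{mono}), together with eq. (\ref{Th}), gives $B\ge1/(\gamma Cu^2\psi_u)$ at $v(u)$. That is, $B/R^2\ge1/(4\gamma C\psi_u)$. By the second relation this bound on $B/R^2$ persists up to $v_1$. Hence
\begin{equation}
z(u,v_1)\ge\frac{\psi(v_1)\,[6\gamma m(v_1)]^{1/3}}{4C\psi_u}\longrightarrow\infty ,
\end{equation}
which is a contradiction.

We now define
\begin{equation}
M_1^2=M_c^2\left(1+\frac1{6\gamma Mu_+^3}\right),\qquad M_2^2=M_c^2\left(1+\frac1{6\gamma Mu_-^3}\right).
\label{M12}
\end{equation}
The limit equations are unchanged when $\psi$, $\Theta$ and $Z$ are multiplied by a constant $A$, $m$ by $A^2$, and $u$ and $x$ by $A^{-2/3}$. So $Mu_\pm^3$ do not depend on the amplitude of $\psi$. Since $8M_c^2=6\gamma$,
\begin{equation}
\begin{aligned}
M<M_1&\iff u_+^{-3}+6\gamma M>(2M)^3,\\
M>M_2&\iff u_-^{-3}+6\gamma M<(2M)^3 .
\end{aligned}
\label{crit}
\end{equation}

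\paragraph{Proof of (i).}
Choose $u_1$ so close to $u_+$ that $u_1^{-3}+6\gamma M>8M^3$, and such that $\max_v|z(u_1,v)|>1$ for the limit solution. For $u\le u_1$ the function $R^3-8m^3=u^{-3}+6\gamma m-8m^3$ is concave in $m$ and positive at $m=0$ and $m=M$. So $F$ has a positive lower bound in the shell up to $u_1$.

For small $\delta$ this lower bound persists, and $|z|$ still exceeds 1 somewhere on $u=u_1$. There is therefore a first value $u_\delta<u_1$ at which $|z|=1$, say at $v=v_\delta$. For $u<u_\delta$ we have a smooth solution of the field equations. By eq. (\ref{curv}), its scalar curvature diverges as $(u,v)\to(u_\delta,v_\delta)$.

Apply proposition \ref{exist} behind the shell, for each $u_*<u_\delta$. There $m=M+o(1)$ and $\gamma a^2=O(\delta)$, and all outgoing rays start a definite distance outside $R=2M$. So $\ell R$ has a uniform positive lower bound, and every ray with $u<u_\delta$ reaches infinity with $F>0$. Since $\ell\ln\nu=O(R^{-2})$ (see appendix \ref{appB}), $\nu$ is bounded uniformly in $v$ and in $u<u_\delta$. These rays thus stay within a bounded radial distance of the outgoing ray from the outer edge of the initial shell. In other words, they arrive at bounded retarded time.

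The bounds are uniform, so behind the shell the solution extends to the ray $u=u_\delta$. A distant observer at fixed $R$ reaches this ray in finite proper time. Suppose that a smooth development with Cauchy surfaces for both metrics contained this event. Its past with respect to the sound cones, down to the initial slice, would be compact, and would have bounded curvature. But by uniqueness this past contains the points $(u,v_\delta)$ with $u$ just below $u_\delta$, which is a contradiction.

\paragraph{Proof of (ii).}
By eq. (\ref{crit}) we can choose $u_*<u_-$ with $u_*^{-3}+6\gamma M<8M^3$. For small $\delta$ we then have $|z|<1$ in the shell up to $u_*$, and $F$ is negative and bounded away from zero at $(u_*,1)$. Propositions \ref{exist} and \ref{hor} apply. Behind the shell $m=M+o(1)$ and $\gamma a^2=O(\delta)$, so by eq. (\ref{ode}) both event horizons cross $v=1$ at $R=2M+o(1)$.

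We trace them back through the shell. By eq. (\ref{order}) the light event horizon stays in $u\le u_*$. Along it $dR/dv=\frac12\delta\Lambda(1-z^2)F=O(\delta)$, so it meets the front at $R=2M+o(1)$. By eq. (\ref{limit}) the sound event horizon meets the front at
\begin{equation}
R=(8M^3-6\gamma M)^{1/3}+o(1)=2M\left(1-M_c^2/M^2\right)^{1/3}+o(1).
\end{equation}
In the flat interior the front is a cone $t+R=t_0$, and an outgoing ray that meets it at radius $R$ leaves the center at $t_0-2R$. This gives eq. (\ref{window}).

\paragraph{Proof of (iii).}
Take the profiles $\psi_j=\sqrt2\,\psi\cos jv$. They are uniformly bounded, their masses tend to $M$, and $\sigma_j=\max_v|\int_0^v\psi_j\,dv|$ tends to zero. Fix $u_1$, and let $\bar Z(v)$ be the maximum of $|Z|$ over $u\le u_1$ in the limit solution. While $|Z|$ is below a small constant, eqs. (\ref{poly}) with $N\le1$ and $x\le u_1$ show that $\Theta$ and $\Lambda$ are bounded and that $|\Lambda\Theta-\psi_j|\le C\bar Z$. The equation for $\partial_vZ$ then gives
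\begin{equation}
\bar Z(v)\le\sigma_j+C\int_0^v\bar Z\,dv .
\end{equation}
By Gronwall's inequality and continuity, for large $j$ the solution exists up to $u_1$ with $z=O(\sigma_j)$. Hence $u_-\to\infty$ and $M_2\to M_c$.

Next take profiles $\psi\ge0$ of a fixed mass which are fixed and positive on $(0,\frac12]$, and which have a narrow peak of height $H$ in $(\frac12,1)$. Fix $u>0$ and suppose that $u_+\ge u$. As above, $\Theta\ge\psi$ and $B$ is nondecreasing in $v$. Moreover $B(u,\frac12)$ is positive and independent of $H$. At the peak,
\begin{equation}
z\ge\gamma H\,B(u,\tfrac12)\,(u^{-3}+6\gamma M)^{-1/3},
\end{equation}
which exceeds 1 for large $H$. Hence $u_+\to0$ and $M_1\to\infty$ as $H\to\infty$.
\end{proof}

The two thresholds $M_1$ and $M_2$ coincide unless $\max_v|z|$ first touches 1 without crossing it. For $\gamma=0$ the same equations have $z=0$, and $R=1/u$ in the limit. So thin shells of the free field always form trapped spheres, which supplies examples for theorem \ref{general}.

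Neither outcome requires fine tuning. For fixed $\delta$ and $R_1$, the proofs of singularity formation and of black hole formation use only strict inequalities on compact regions, together with the hypotheses of propositions \ref{exist} and \ref{hor}. With $h$ and $K$ slightly enlarged, all of these survive small smooth spherical perturbations of the data supported in a fixed compact set.

The black holes in (ii) also show that a slicing can fail where nothing is singular. For a time function with unit normal derivative $\Pi$ of the field, $\tilde g^{tt}$ has the sign of $\Pi^2-\alpha^2c_s^2$. If the normal stays bounded in the frame $k,n$, then $\Pi$ reaches order $\delta^{-1/2}$ in the shell while $c_s$ stays bounded, so $\tilde g^{tt}$ becomes positive. The function $u+v$ is nevertheless a good time coordinate there for both metrics, because the sound cones contain the light cones.

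\section{Conclusions}

A large black hole formed from k-essence behaves as the simulations of \cite{ags,lzkm} suggest, for every smooth Lagrangian with a free field limit. To leading order the separation of its horizons depends on the Lagrangian only through $\Lag_{XX}(0)$. With $\kappa$ restored, it is $-\Lag_{XX}(0)/\kappa$ times the logarithmic growth rate of the mass. The horizons merge because only a finite amount of mass is available to fall in.

For the Lagrangian (\ref{BI}) this picture fails at masses of order
\begin{equation}
M_c=\sqrt{\frac{3}{8\kappa\alpha^2}} .
\end{equation}
Initially weak thin shells with mass at most $M_c$ form curvature singularities that can be detected from infinity. So weak cosmic censorship fails in this model for an open set of spherical data, and a change of time coordinate cannot in general cure the breakdown of the evolution. Just above $M_c$ the escape region can be large. The center spends a time $4M$ inside the event horizon before the front of the shell would reach it, and by eq. (\ref{window}) the fraction of that time during which it can signal to infinity approaches one as $M\to M_c$.

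These results concern the classical theory in spherical symmetry. The escape we establish is across the event horizon, and the singularities are shown to be visible by means of sound, which is the fastest signal in the model. We have not determined whether the particular simulations that failed in \cite{ags,lzkm} were approaching a singularity or only a failure of the slicing, since both occur. It would be interesting to settle this by integrating eqs. (\ref{eqR})--(\ref{eqln}) numerically, and to find the pointwise rate at which the horizons merge.

\appendix
\section{Sound ray coordinates}\label{appA}

All tensors in this appendix live on the two dimensional space of symmetry spheres. Put $p=k(\phi)$ and $q=n(\phi)$. The inverse metric is $-(k\otimes n+n\otimes k)$, so
\begin{equation}
X=pq,\qquad k(R)=\tfrac12F,\qquad \nabla R=k-\tfrac12Fn .
\end{equation}
With eq. (\ref{rays}) this gives eq. (\ref{eqR}). Let $\sigma=z/X$, $s=\sigma p^2=\gamma a^2$ and $\bar s=\sigma q^2=\gamma b^2$. The definition of $z$ is equivalent to $2\sigma\Lag_X=-(1+z)^2\Lag_{XX}$. Comparing components then shows that
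\begin{equation}
\tilde g^{ab}=-\frac{\Lag_X}{(1+z)^2}\left(\ell^a\lb^b+\lb^a\ell^b\right).
\end{equation}
The angular directions contribute $2\Lag_X\nabla R\cdot\nabla\phi/R$ to the k-essence equation, which therefore becomes
\begin{equation}
\nabla\nabla\phi(\ell,\lb)=(1+z)^2\,\frac{p-\frac12Fq}R .
\label{wave}
\end{equation}

The radial and time components of the Einstein equation are
\begin{equation}
\nabla_a\nabla_bR=\frac m{R^2}g_{ab}-\frac R2S_{ab},\qquad S_{ab}=\Lag_X\nabla_a\phi\nabla_b\phi+(2X\Lag_X-\Lag)g_{ab}.
\label{hess}
\end{equation}
They imply $\nabla_am=\frac12R^2S_{ab}\nabla^bR$. Direct substitution gives
\begin{equation}
S(\ell,k)=Ea^2,\qquad S(\lb,n)=Eb^2,\qquad S(\ell,n)=S(\lb,k)=U,
\end{equation}
and eq. (\ref{eqm}) follows.

Define a one-form $\varpi$ by $\nabla_Vk=\varpi(V)k$ and $\nabla_Vn=-\varpi(V)n$. Differentiating $n(R)=-1$ gives $\varpi(V)=-\nabla\nabla R(V,n)$. By eq. (\ref{hess}), $\varpi(\ell)=\omega$ and $\varpi(\lb)=\bar\omega$ as defined in eq. (\ref{omega}). The left hand side of eq. (\ref{wave}) equals
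\begin{equation}
(\lb p-\bar\omega p)-\sigma p^2(\lb q+\bar\omega q)=\frac{1+z}f\,(\lb a-\bar\omega a),
\end{equation}
where we used $f_X/f=-\sigma/(1+z)$. This gives the equation for $a$ in (\ref{eqab}). Exchanging the two null directions gives the one for $b$.

Let $w=\ell\bar s+2\omega\bar s$ and $\bar w=\lb s-2\bar\omega s$. Then
\begin{equation}
[\ell,\lb]=-\omega\lb-\bar\omega\ell-wk+\bar wn=-(\omega+\eta)\lb+(\bar\eta-\bar\omega)\ell,
\label{comm}
\end{equation}
with
\begin{equation}
\eta=\frac{sw-\bar w}{1-z^2},\qquad \bar\eta=\frac{\bar s\bar w-w}{1-z^2}.
\label{eta}
\end{equation}
The condition $[\lambda\ell,\nu\lb]=0$ is then eq. (\ref{eqln}). When $\gamma$ is constant, $w=2\gamma b(1+z)W$ and $\bar w=2\gamma a(1+z)W$. In general, eq. (\ref{eqab}) expresses $w$ and $\bar w$ through $R,m,a,b$ and the two further unknowns $a_1=\ell a$ and $b_1=\lb b$. Applying eq. (\ref{comm}) to $a$ and $b$ expresses $\lb a_1$ and $\ell b_1$ through the same quantities. Thus $(R,m,b,b_1,\nu)$ are evolved in $v$ and $(a,a_1,\lambda)$ are evolved in $u$.

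The remaining relations are constraints: the equations for $\lb R$ and $\lb m$, and the definitions of $a_1$ and $b_1$. Their violations obey a linear homogeneous system, and so vanish if they vanish initially, provided that the prescribed derivatives of $a,b,R,m$ satisfy eq. (\ref{comm}) identically. For $a$ and $b$ this holds by construction. For $R$ it is the symmetry of the right hand side of eq. (\ref{hess}). For $m$ it is the conservation of the Kodama current \cite{kodama},
\begin{equation}
\nabla^a\left(R^2T_{ab}\,\varepsilon^{bc}\nabla_cR\right)=0,
\end{equation}
where $T_{ab}$ is the stress-energy and $\varepsilon_{ab}$ the area form. This holds because eq. (\ref{wave}) gives $\nabla^a(R^2T_{ab})=2R\Lag\nabla_bR$, and the right hand side of eq. (\ref{hess}) is a linear combination of $g_{ab}$ and $T_{ab}$.

Conversely, take a solution of the system and its constraints with $|z|<1$. Eq. (\ref{rays}) defines $k$ and $n$, and hence a metric. Eq. (\ref{comm}) says that $\varpi$ is its torsion-free connection. Eq. (\ref{eqab}) says that the one-form with components $p,q$ is closed and that its potential obeys eq. (\ref{wave}). Eqs. (\ref{eqR}) and (\ref{eqm}) give the contractions of eq. (\ref{hess}) with the independent vectors $n$ and $\nabla R$. The angular Einstein equation follows from the Bianchi identity, since $\nabla R\ne0$.

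\section{Estimates in the exterior region}\label{appB}

Here we prove proposition \ref{exist}. The use of the mass flux together with the redshift follows the treatment of the free field in \cite{dr}.

We work where $R\ge1/(2K)$ and argue by continuity. Assume that in the past of some point of ${\cal Q}$
\begin{equation}
|\theta|,|\zeta|,|\ell\theta|,|\lb\zeta|\le Ah,\qquad \tfrac12m_0\le m\le m_0+Ah^2 .
\label{boot}
\end{equation}
We will recover these bounds with a constant $C$ that is independent of $A$. In this appendix $\mu$ denotes $\epsilon h^2$ times a constant that may depend on $A$, so $\mu$ can be made as small as we like after $A$ is chosen. Eqs. (\ref{eqR})--(\ref{eqab}) give
\begin{align}
\ell R&=\tfrac12F+O(\mu R^{-2}), & \lb R&=-1+O(\mu R^{-2}),\\
\ell m&=\tfrac12\theta^2(1+O(\mu)), & \lb m&=-\tfrac14F\zeta^2+O(\mu h^2R^{-2}),\label{Bm}\\
\ell\zeta&=-\frac{m\zeta}{R^2}+\frac\theta R+O(\mu hR^{-3}), & \lb\theta&=\frac{\zeta^2\theta}{2R}-\frac{F\zeta}{2R}+O(\mu hR^{-3}).\label{Bz}
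\end{align}
Also $\eta$, $\bar\eta$, $\omega-m/R^2$ and $\bar\omega-\zeta^2/(2R)$ are all $O(\mu R^{-3})$.

Each error term in eq. (\ref{Bz}) is a sum of terms consisting of $\epsilon R^{-3}$, a monomial of degree at least three in $\theta,\zeta$, and a smooth function of $1/R$, $m$ and $\epsilon\theta\zeta/R^2$. By eq. (\ref{boot}), its derivatives along $\ell$ and $\lb$ are therefore also $O(\mu hR^{-3})$. Integrals below are taken along ingoing rays with respect to the parameter of $\lb$, which is comparable to $|dR|$.

\paragraph{A bound for $\zeta$ in terms of $m$.}
Since $\ell m\ge\theta^2/3$, we have $m\ge m_0$. Eq. (\ref{Bz}) and the inequality $2\theta\zeta/R\le m\zeta^2/R^2+\theta^2/m$ give
\begin{equation}
\ell(\zeta^2)\le-\frac{m\zeta^2}{R^2}+\frac{\theta^2}m+O(\mu h^2R^{-3}).
\end{equation}
Where $|\zeta|\ge h$ the first term dominates the error, so $\ell(\zeta^2)\le3\,\ell\ln m$. Every outgoing ray starts with $|\zeta|\le h$. Hence
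\begin{equation}
\zeta^2\le h^2+3\ln(m/m_0).
\label{zm}
\end{equation}

\paragraph{The mass.}
Follow an ingoing ray from $\Sigma$, and let $R_2=4(m_0+2h^2)$. While $R\ge R_2$ and $m\le m_0+2h^2$, we have $F\ge\frac12$ and
\begin{equation}
\lb m\le-\tfrac18\zeta^2+O(\mu h^2R^{-2}).
\end{equation}
For small $\mu$ the error integrates to less than $h^2/2$. So $m\le m_0+\frac32h^2$ on the whole part of the ray with $R\ge R_2$, and $\int\zeta^2\le12h^2$ there.

The rest of the ray has bounded length. On it we use $-F\le2m/R$ and eq. (\ref{zm}) to obtain
\begin{equation}
\lb\ln(m/m_0)\le\frac{\zeta^2}{2R}+O(\mu h^2)\le C\left(h^2+\ln(m/m_0)\right).
\end{equation}
Gronwall's inequality gives $\ln(m/m_0)\le Ch^2$. Since $h\le K$, on the whole ray
\begin{equation}
m\le m_0+Ch^2,\qquad |\zeta|\le Ch,\qquad \int\zeta^2\le Ch^2 .
\label{flux}
\end{equation}

\paragraph{The field $\theta$.}
By eq. (\ref{flux}) and the Cauchy-Schwarz inequality, $\int\zeta^2/R\le C$ and $\int|\zeta|/R\le Ch$. Integrating the second equation in (\ref{Bz}) from $\Sigma$ gives $|\theta|\le Ch$.

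\paragraph{Derivatives.}
The bounds obtained so far imply
\begin{equation}
|\ell\zeta|,|\lb\theta|\le Ch/R,\qquad |\ell m|,|\lb m|\le C,\qquad |\ell F|\le C/R .
\end{equation}
Differentiating eq. (\ref{Bz}) and commuting with eq. (\ref{comm}), we find
\begin{equation}
\left|\ell(\lb\zeta)+\frac{2m}{R^2}\,\lb\zeta\right|\le\frac{Ch}{R^2},\qquad
\left|\lb(\ell\theta)-\frac{\zeta^2}R\,\ell\theta\right|\le\frac{Ch}{R^2}.
\end{equation}
Here the terms that depend on $A$ are $O(\mu hR^{-3})$ and have been absorbed. The first inequality shows that $|\lb\zeta|$ decreases along outgoing rays whenever it exceeds $Ch/(2m_0)$. The second can be integrated from $\Sigma$ using eq. (\ref{flux}). With a new constant, $|\lb\zeta|\le Ch$ and $|\ell\theta|\le Ch$.

Choosing $A$ larger than all the constants $C$, and then $\epsilon h^2$ small, we have strictly improved eq. (\ref{boot}). So the bounds hold wherever the solution exists.

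\paragraph{Continuation.}
By eqs. (\ref{eqln}) and (\ref{flux}), $|\ln\lambda|\le\int(|\bar\omega|+|\bar\eta|)\le C$. Also $\partial_v\ln\nu=\lambda\,O(R^{-2})$, so $\ln\nu$ is bounded on bounded sets. On bounded subsets of ${\cal Q}$ all the unknowns thus stay in a compact set on which the equations are smooth and $z$ is small. The solution therefore continues until $R=1/(2K)$. There $F\le-3$, so $R$ decreases along all four null directions and this boundary is spacelike for both metrics. This completes the proof.

\end{document}
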